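\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Stationary varifolds at crossings]{Regularity of stationary varifolds at crossings of two hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a stationary integral $n$-varifold in $\RR^{n+1}$. We show that if one tangent cone of $V$ at a point is the sum of two distinct hyperplanes, then near that point $V$ is the sum of two smooth minimal hypersurfaces. When the angle is $\pi/3$ we require $V$ to be a cycle mod $2$. No stability is assumed. As a consequence, an isolated singularity of an embedded minimal surface in $\RR^3$ with density less than $3$ is removable, unless all of its tangent cones are double planes.
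\end{abstract}

\maketitle

\section{Introduction}

A central question about stationary integral varifolds is how much a tangent cone reveals about the varifold itself. Allard \cite{All} showed that a multiplicity one plane forces smoothness, and Simon \cite{Sim} obtained regularity near triple junctions. The singular set has recently been shown to have measure zero \cite{OAI}, but little is known about its structure without a stability or minimizing hypothesis.

In codimension one the next cone to consider is a \emph{cross}, by which we mean the sum of two distinct hyperplanes through the origin, each with multiplicity one. The obstacle here is Scherk's singly periodic surface, whose rescalings are smooth and converge to a cross. One can therefore imagine smaller and smaller Scherk necks accumulating at a point where the tangent cone is a cross. Our main result shows that this never happens. The terminology is recalled in Section~\ref{s:prelim}.

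\begin{theorem}\label{thm:main}
Let $V$ be a stationary integral $n$-varifold in an open subset of $\RR^{n+1}$, $n\geq2$. Suppose that one tangent cone of $V$ at $X_0$ is a cross. If the angle of the cross is $\pi/3$, assume also that $V$ is a cycle mod $2$.

Then near $X_0$ the varifold $V$ is the sum of two smooth embedded minimal hypersurfaces which meet transversally.
\end{theorem}

This follows by rescaling from an $\epsilon$-regularity theorem, which says that a single point of density two excludes necks everywhere nearby.

\begin{theorem}\label{thm:eps}
Let $\bC$ be a cross and let $V$ be a stationary integral $n$-varifold in $B_1\subset\RR^{n+1}$, which is a cycle mod $2$ if the angle of $\bC$ is $\pi/3$. If $V$ is sufficiently close to $\bC$, then either
\begin{itemize}
\item[(i)] $V$ has density less than $2$ at every point of $B_{1/2}$, or
\item[(ii)] in $B_{1/2}$, $V$ is the sum of two smooth minimal graphs, close in $C^2$ to the two hyperplanes of $\bC$.
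\end{itemize}
\end{theorem}

\begin{remark}
Scherk's surfaces show that (i) occurs. For $n=3$, the cones over Lawson's surfaces $\xi_{g,1}\subset S^3$ of large genus \cite{Law} show that $V$ can be singular in case (i). The angle $\pi/3$ is special because such a cross can be opened into two triple junctions.
\end{remark}

One application concerns the Isolated Singularities Conjecture, which goes back to Gulliver--Lawson \cite{GL}; see \cite[Conjecture 4]{MW}. It predicts that a properly embedded minimal surface in a punctured three-dimensional ball extends smoothly across the puncture. This is known for stable surfaces \cite{GL} and under a scale invariant curvature bound \cite{MPR}.

\begin{corollary}\label{cor:isolated}
Let $M$ be a properly embedded minimal surface in $B_1\setminus\{0\}\subset\RR^3$ with density less than $3$ at the origin. Then either $M$ extends smoothly across the origin, or every tangent cone there is a plane with multiplicity two.
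\end{corollary}

To see this, recall that $M$ defines a stationary cycle mod $2$ in $B_1$. The link of a tangent cone is a geodesic net whose vertices have degree $2$ or $4$, counted with multiplicity. Balancing makes every edge continue straight through such a vertex, so the cone is a sum of at most two planes. Allard's theorem handles one plane, and Theorem~\ref{thm:main} excludes a cross. We do not treat the double plane, so the conjecture itself is not settled here. In higher dimensions we obtain the following.

\begin{corollary}\label{cor:structure}
Let $V$ be a stationary integral $n$-varifold in an open subset of $\RR^{n+1}$ which is a cycle mod $2$. Outside a set of Hausdorff dimension at most $n-2$, each point of the support with density less than $3$ either has a double hyperplane as a tangent cone, or has a neighbourhood in which $V$ is one smooth hypersurface or two smooth transverse hypersurfaces.
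\end{corollary}

Indeed, by Almgren's stratification, outside such a set some tangent cone is the product of $\RR^{n-1}$ with a balanced sum of two or four rays.

Earlier regularity results near a cross all contain a hypothesis which rules out necks from the start. Simon's method \cite{Sim}, and its extension by Colombo--Edelen--Spolaor \cite{CES}, need points of top density all along the axis of the cone. Becker-Kahn \cite{BK} works with two-valued Lipschitz graphs, and the theory of Wickramasekera \cite{Wic} and Minter--Wickramasekera \cite{MinW} uses stability. In a global direction, Bi \cite{Bi} has just proved that a connected, properly embedded minimal surface in $\RR^3$ with density two at infinity is a catenoid or a Scherk surface, extending Meeks--Wolf \cite{MW}. We do not use that classification.

Our approach adapts an idea of Lotay--Schulze--Sz\'ekelyhidi \cite{LSS}, who studied ancient Lagrangian mean curvature flows with a blow-down given by two planes meeting along a line. They show that a normalized height function converges to a solution of the linear equation on each plane separately, even across the codimension one intersection. They then isolate the leading term with a three annulus lemma, and play it against the rigidity at points of density two. In their work the planes are told apart by the Lagrangian angle. We have no such function, and use instead the first variation in two directions, each tangent to one of the hyperplanes.

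To describe the argument, write $V$ as two Lipschitz graphs, up to an error recorded by a measure $\mu$. The first main step is to show that, after subtracting two exact minimal graphs, the normalized height converges to zero (Proposition~\ref{prop:height}). What remains at leading order is a matrix valued measure $\nu\geq0$ on the axis, similar to Lin's defect measures for harmonic maps \cite{Lin}. It is comparable to the limit of $\mu$, and satisfies
\[
\dv\big(\nu+(\tr\nu)I\big)=0 .
\]
For $n=2$ this says that the size of the necks is constant along the axis. In general the matrix is uniformly elliptic, so $\nu$ has a doubling property, just as for the adjoint solutions of Fabes--Stroock \cite{FS}. This gives our three annulus lemma, Proposition~\ref{prop:three}.

At a point of density two, a version of Simon's estimate \cite{Sim} makes $\mu$ decay too quickly to be doubling. The necks could still vanish there to infinite order. The proof is completed by a covering argument, Proposition~\ref{prop:vanish}, which shows that in fact $\mu=0$.

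\section{Preliminaries}\label{s:prelim}

Here we fix notation and construct the two graphs and the measure $\mu$.

\subsection{Varifolds}
We use freely the monotonicity formula, the constancy theorem, and Allard's compactness and regularity theorems \cite{SimGMT}. We write $\|V\|$ for the weight measure of $V$ and $N$ for a unit normal. Closeness of varifolds refers to weak convergence. We call $V$ a \emph{cycle mod $2$} if its multiplicity defines a flat chain mod $2$ without boundary. By White \cite{Whi}, this property passes to limits of stationary integral varifolds.

Write points of $\RR^{n+1}$ as $X=(x,y,z)$ with $z\in\RR^{n-1}$, and let $\pi(X)=w=(y,z)$. Open balls in $\RR^n$ are called discs and are denoted $D_r(w)$. The $z$-component of $N$ is $N_z$. After a rotation, our cross $\bC$ is the sum of the graphs $x=\pm\lambda y$ for some $\lambda\in(0,1]$. We set
\[
\bl_0=(\lambda y,-\lambda y),\qquad L=\{x=y=0\},
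\]
and also view the axis $L$ as a subset of $\RR^n$. A stationary integral varifold is \emph{admissible} if $\lambda\neq1/\sqrt3$ or if it is a cycle mod $2$.

We will use two small parameters. First $\delta$ is chosen depending on $n,\lambda$, and then $\eta\ll\delta$ is fixed in the proof of Proposition~\ref{prop:defect}. Until then, constants $C,c>0$ depend only on $n,\lambda$ unless stated otherwise.

\begin{lemma}\label{lem:1d}
Let $W$ be a stationary integral $1$-varifold in the $(x,y)$-plane. Suppose that outside a compact set $W$ consists of four multiplicity one rays, with directions within $C\delta$ of the four directions of $x=\pm\lambda y$. If $\lambda=1/\sqrt3$, suppose that $W$ has no triple junctions. Then $W$ is the sum of two lines.
\end{lemma}

\begin{proof}
The four unit directions sum to zero, so they form two antipodal pairs. The density at infinity is $2$. If some point has density at least $2$, then $W$ is a cone about that point and we are done.

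Otherwise, by Allard--Almgren \cite{AA}, $W$ is a finite network of multiplicity one edges meeting in triple junctions. By the maximum principle a component with at most two ends is a line. A component containing a junction must then contain all four ends. Its edge directions differ by multiples of $\pi/3$, which our assumptions exclude. So $W$ consists of two disjoint lines, which is impossible since they are not parallel.
\end{proof}

\subsection{Set-up}\label{ss:setup}
Until Section~\ref{s:proof}, $V$ is admissible in $\RR\times D_{10}$, is supported in $\{|x|\leq11\}$, and is close to $\bC$. In particular $\|V\|(B_r(X))\leq Cr^n$ for $\pi(X)\in D_9$ and $r\leq1/2$.

A \emph{pair} $\bl=(l_+,l_-)$ consists of two affine functions on $\RR^n$. Its \emph{tilt} is $\max_\pm|\nabla l_\pm\mp\lambda\be_y|$.

\begin{definition}\label{def:good}
We say that $V$ is \emph{$\eta$-close to $\bl$ over $D_r(w)$} if the following hold.
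\begin{itemize}
\item[(a)] Over $D_r(w)$, the support of $V$ is within vertical distance $\eta r$ of the union of the graphs of $l_\pm$.
\item[(b)] Over $D_r(w)\cap\{|l_+-l_-|>3\eta r\}$, $V$ is the sum of the graphs of two smooth functions $u_\pm$ with $r^{-1}|u_\pm-l_\pm|+|\nabla u_\pm-\nabla l_\pm|\leq\eta$.
\end{itemize}
The disc is \emph{good} if this holds for a pair of tilt at most $\delta$. For $w\in D_8$ let
\[
\ell(w)=\inf\{r>0 : D_s(w)\text{ is good for all }s\in[r,1]\}.
\]
We call $D_s(w)$ \emph{regular} if $\ell(w)<s\leq1$, and fix a corresponding pair $\bl_{w,s}$.
\end{definition}

By Allard's theorem $\sup\ell\to0$ as $V\to\bC$, and we assume that $\ell\leq1/100$. For a regular disc, with $\bl_{w,s}=(l_+,l_-)$, put
\[
\Omega_{w,s}=D_{s/2}(w)\cap\{|l_+-l_-|>6\eta s\}.
\]
Let $\Omega$ be the union of these sets and let $K=\overline{D_7}\setminus\Omega$. Over $\Omega$ the varifold consists of two disjoint graphs, which are distinguished by their slopes. This defines $\bu=(u_+,u_-)$ on $\Omega$, with $|\nabla u_\pm\mp\lambda\be_y|\leq2\delta$. We define the \emph{defect} to be the measure
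\[
\mu(E)=\|V\|\big(\pi^{-1}(E\cap K)\big)+\mathcal{L}^n(E\cap K).
\]

\begin{lemma}\label{lem:approx}
\begin{itemize}
\item[(i)] The map $\bu$ is Lipschitz on $\Omega$, with constant $C$.
\item[(ii)] If $D_s(w)$ is regular, then $\mu(D_{s/2}(w))\leq C\eta s^n$.
\item[(iii)] For $\mu$-a.e.\ $w$ we have $\limsup_{s\to0}s^{-n}\mu(D_s(w))\geq c$ and $\ell(w)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that two good discs have radii comparable to $s$ and share a disc of comparable radius. On most of the shared disc their pairs approximate the same two graphs, so the pairs differ by at most $C\eta s$ on both discs. Summing over dyadic radii gives
\begin{equation}\label{eq:tele}
|\bu(w')-\bl_{w,t}(w')|\leq C\eta t\qquad\text{for }w'\in\Omega_{w,s},\ s\leq t\leq1 .
\end{equation}

Now let $w_k'\in\Omega_{w_k,s_k}$ for $k=1,2$, with $s_1\geq s_2$, and let $d=|w_1'-w_2'|$. Since $\bu$ is bounded we may assume $d\leq1/4$. If $d\leq\eta s_1$, the segment joining the two points lies in the region (b) of $D_{s_1}(w_1)$, where the gradients are bounded. Otherwise let $t=\max(s_1,4d)$, so that $\eta t\leq d$. Both $D_t(w_1)$ and $D_t(w_2)$ contain $D_{t/4}(w_2')$, and \eqref{eq:tele} gives $|\bu(w_1')-\bu(w_2')|\leq Cd+C\eta t\leq Cd$. This proves (i).

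Over $K\cap D_{s/2}(w)$, the support of $V$ lies within $C\eta s$ of the $(n-1)$-plane where the graphs of $\bl_{w,s}$ meet. It can be covered by $C\eta^{1-n}$ balls of radius $C\eta s$. The set $K\cap D_{s/2}(w)$ itself lies in a slab of width $C\eta s$. This gives (ii).

The first claim in (iii) follows from the density theorem, applied to each of the two measures defining $\mu$. The second then follows from (ii), since $\eta$ is small.
\end{proof}

We extend $\bu$ to $\RR^n$ with Lipschitz constant $C$.

\subsection{The stopping scale}
A disc stops being good either because the sheets have tilted, or because $V$ is not invariant along the axis.

\begin{lemma}\label{lem:stop}
There is $c_\eta>0$ with the following property. If $\ell=\ell(w)>0$, then either $\bl_{w,2\ell}$ has tilt at least $\delta/2$, or
\begin{equation}\label{eq:neck}
\int_{\pi^{-1}(D_{2\ell}(w))}|N_z|^2\,d\|V\|\geq c_\eta\ell^n .
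\end{equation}
\end{lemma}

\begin{proof}
Suppose not. After rescaling we have admissible $V_i$, which are $\eta$-close over $D_2$ to pairs $\bl_i$ of tilt less than $\delta/2$, with $\int|N_z|^2\,d\|V_i\|\to0$ over $D_2$. By the definition of $\ell$, some disc $D_{s_i}$ with $s_i\in[1/2,1]$ is not good. After passing to a subsequence we are in one of two cases.

In the first case $|l_{i,+}-l_{i,-}|>6\eta$ on $D_{3/2}$. Then $V_i$ consists of two minimal graphs over $D_{3/2}$. Up to additive constants they converge locally smoothly to minimal graphs independent of $z$, which are affine. The tilt of the limit is at most $\delta/2+\eta$, so $D_{s_i}$ is good for large $i$, a contradiction.

In the second case, after vertical translations, the $\bl_i$ converge to a pair $\bl$ whose slab $\{|l_+-l_-|\leq6\eta\}$ meets $\overline{D_{3/2}}$. A limit of the $V_i$ has $N_z=0$, so over $D_2$ it is a product $W\times\RR^{n-1}$. Outside the slab it consists of affine graphs. Since $\delta,\eta$ are small, the slab meets $\{z=0\}$ inside $\{|y|\leq7/4\}$. We can therefore extend the four outer segments of $W$ to rays and apply Lemma~\ref{lem:1d}. The limit is thus the sum of the graphs of a pair of tilt at most $\delta/2+\eta$. By Allard's theorem and the convergence of supports, $D_{s_i}$ is again good for large $i$.
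\end{proof}

\section{The limiting equation}

\subsection{A system for the two sheets}
For $p\in\RR^n$ let
\[
\omega(p)=\sqrt{1+|p|^2},\qquad T(p)=p/\omega(p),\qquad S(p)=\omega(p)\be_y-p_yT(p).
\]
The first variations of the graph of $u$ along $\phi(w)\be_x$ and $\phi(w)\be_y$ are $\int T(\nabla u)\cdot\nabla\phi$ and $\int S(\nabla u)\cdot\nabla\phi$. At $p=\pm\lambda\be_y$ we have $DT=a$ and $DS=\mp\lambda a$, for one and the same positive definite matrix $a$.

The vector $\frac12(\be_x\mp\lambda^{-1}\be_y)$ is tangent to the hyperplane $x=\mp\lambda y$. Varying in these two directions leads to $\bA=(A_+,A_-)$, where
\[
A_\pm(p_+,p_-)=\tfrac12\big(T(p_+)+T(p_-)\big)\mp\tfrac1{2\lambda}\big(S(p_+)+S(p_-)\big).
\]
The linearization of $\bA$ at $\nabla\bl_0$ is $(q_+,q_-)\mapsto(aq_+,aq_-)$. Thus the two sheets decouple to first order.

By cutting off its quadratic remainder, we modify $\bA$ outside the set where $|p_\pm\mp\lambda\be_y|\leq2\delta$, so that $D\bA$ is everywhere within $C\delta$ of this linearization. Since $V$ is stationary and $\bu$ is Lipschitz,
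\begin{equation}\label{eq:approx}
\Big|\int\bA(\nabla\bu)\cdot\nabla\phi\Big|\leq C\int|\nabla\phi|\,d\mu\qquad\text{for }\phi\in C^1_c(D_7,\RR^2).
\end{equation}
By mollification this also holds for compactly supported Lipschitz $\phi$, with $|\nabla\phi|$ on the right replaced by the local Lipschitz constant.

We compare $\bu$ with $H^1$ solutions of
\begin{equation}\label{eq:system}
\dv\bA(\nabla\bh)=0 .
\end{equation}
The operator is strongly monotone, so the Dirichlet problem is uniquely solvable. The derivatives of $\bh$ solve a linear system whose coefficients are within $C\delta$ of constants. For small $\delta$, Campanato's perturbation argument \cite{Gia} therefore gives, for a solution on $D_1$ and any pair $\bl$,
\begin{equation}\label{eq:interior}
\|\nabla(\bh-\bl)\|_{C^{0,1/2}(D_{1/2})}\leq C\|\bh-\bl\|_{L^2(D_1)} .
\end{equation}
Schauder theory then controls the higher derivatives in the interior. Note that $\dv S(\nabla h)=-h_y\dv T(\nabla h)$. Hence, wherever $|\nabla h_\pm\mp\lambda\be_y|<2\delta$, the system \eqref{eq:system} says precisely that both $h_\pm$ solve the minimal surface equation.

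\begin{lemma}\label{lem:energy}
Let $D=D_r(w)\subset D_7$, and let $\bh$ solve \eqref{eq:system} in $D$ with boundary values $\bu$. Then
\[
\int_D r^{-2}|\bu-\bh|^2+|\nabla(\bu-\bh)|^2\leq C\mu(D).
\]
\end{lemma}

\begin{proof}
Let $\bv=\bu-\bh$. By Lipschitz truncation \cite{DMS}, for each $t>0$ there is $\bv^t\in W^{1,\infty}_0(D)$ with $|\nabla\bv^t|\leq Ct$ and $\mathcal{L}^n(\{\bv^t\neq\bv\})\leq Ct^{-2}\int|\nabla\bv|^2$. It follows that $\int|\nabla(\bv-\bv^t)|\leq Ct^{-1}\int|\nabla\bv|^2$. Since $\bA(\nabla\bu)$ is bounded, monotonicity and \eqref{eq:approx} give
\[
c\int_D|\nabla\bv|^2\leq\int_D\bA(\nabla\bu)\cdot\nabla\bv\leq Ct\mu(D)+Ct^{-1}\int_D|\nabla\bv|^2 .
\]
We take $t$ to be a large constant and use the Poincar\'e inequality.
\end{proof}

\subsection{Flat discs}
We use three scale invariant quantities:
\begin{align*}
m(w,r)&=r^{-n}\mu(D_r(w)),\\
e(w,r)^2&=\min_{\bl}\ r^{-n-2}\int_{D_r(w)}|\bu-\bl|^2,\\
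f(w,r)^2&=m(w,r)+\min_{\mathbf{c}\in\RR^2}r^{-n-2}\int_{D_r(w)}|\bu-\bl_0-\mathbf{c}|^2 .
\end{align*}
Note that $f(0,5)\to0$ as $V\to\bC$. Let $\bh$ be as in Lemma~\ref{lem:energy}. Comparing $\bu$ with the affine Taylor polynomial of $\bh$ at $w$, and using \eqref{eq:interior}, we find a fixed power $\theta_1$ of $1/4$ such that
\begin{equation}\label{eq:decay}
e(w,\theta_1r)^2\leq\tfrac18e(w,r)^2+Cr^{-n-2}\int_{D_r(w)}|\bu-\bh|^2 .
\end{equation}

\begin{lemma}\label{lem:drift}
If $D_r(w)\subset D_7$ and $0<s\leq r$, then
\[
f(w,s)\leq Cf(w,r)+C\sum_{k\geq0,\ 4^{-k}r\geq s}m(w,4^{-k}r)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $e_j,m_j$ for the values at radius $\theta_1^jr$, and let $J$ be the largest index with $\theta_1^Jr\geq s$. By \eqref{eq:decay} and Lemma~\ref{lem:energy} we have $e_{j+1}\leq\frac12e_j+Cm_j^{1/2}$. So $\sum_{j\leq J}e_j$ obeys the required bound. The gradients of the minimizing pairs at consecutive radii differ by at most $Ce_j$, and the first is within $Cf(w,r)$ of $\nabla\bl_0$. This bounds $f(w,\theta_1^Jr)$, and hence $f(w,s)$.
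\end{proof}

\begin{definition}
Let $w\in K\cap D_1$ and $r\leq1$. The disc $D_r(w)$ is \emph{$\epsilon$-flat} if $f(w,s)\leq\epsilon$ for all $s\in[r,4]$. A \emph{flat sequence} consists of varifolds $V_i$ as in \S\ref{ss:setup} together with $\epsilon_i$-flat discs, where $\epsilon_i\to0$. We translate and rescale so that each disc becomes $D_1$ and $u_{i,+}(0)=0$, and we write $m_i=\mu_i(D_1)$.
\end{definition}

\begin{lemma}\label{lem:flat}
Along a flat sequence we have $\sup_{D_1}\ell_i\to0$ and $\sup_{K_i\cap D_1}|y|\to0$. Moreover $V_i\to\bC$ over $D_1$, and $\bu_i\to\bl_0$ uniformly on $D_1$ and smoothly away from $L$.
\end{lemma}

\begin{proof}
We claim that, given $\eta'>0$, if $f(w,s)$ is sufficiently small then $V$ is $\eta'$-close over $D_{s/2}(w)$ to a pair $\bl_0+\mathbf{c}$.

Rescale so that $s=1$. Since $\bu$ is Lipschitz, it is uniformly close to some $\bl_0+\mathbf{c}$. Apart from a set of small mass, $V$ lies on the graphs of $\bu$. By the monotonicity formula its support over $D_{3/4}(w)$ is therefore close to the two hyperplanes. Near a point of one hyperplane at a definite distance from the other, any limit as $f\to0$ is an integer multiple of that hyperplane. The slope bound on $\Omega$ puts the multiplicity within $C\delta$ of $1$, so it equals $1$. Allard's theorem proves the claim.

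Now let $D_r(w)$ be $\epsilon$-flat and fix $\theta>0$. For $w'\in D_r(w)$ and $s'\in[\theta r,1]$, we apply the claim with $s=2(s'+r)$. It shows that $D_{s'}(w')$ is good once $\epsilon$ is small depending on $\theta$. Hence $\ell\leq\theta r$ on $D_r(w)$. Using the regular discs of radius $2\theta r$, we see that $K\cap D_r(w)$ lies within $C\theta r$ of the hyperplane where the two components of $\bl_0+\mathbf{c}$ agree, $\mathbf{c}$ being the constant for $s=2r$. As $w\in K$, this hyperplane passes within $C\theta r$ of $w$. All the assertions follow.
\end{proof}

\subsection{Limits of the defect}
We begin with our analogue of the limiting procedure in \cite{LSS}.

\begin{proposition}\label{prop:height}
Consider a flat sequence with $m_i>0$, and let $\bh_i$ solve \eqref{eq:system} in $D_1$ with boundary values $\bu_i$. Then $\int_{D_1}|\bu_i-\bh_i|^2=o(m_i)$.
\end{proposition}

\begin{proof}
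Let $\bv_i=\bu_i-\bh_i$. By Lemma~\ref{lem:energy}, any subsequence of $m_i^{-1/2}\bv_i$ has a further subsequence converging weakly in $H^1_0(D_1)$, and strongly in $L^2$, to some $\overline\bv$. By Lemma~\ref{lem:flat} and \eqref{eq:interior}, both $\nabla\bu_i$ and $\nabla\bh_i$ converge to $\nabla\bl_0$ almost everywhere. So the bounded coefficients $a_i=\int_0^1D\bA(\nabla\bh_i+t\nabla\bv_i)\,dt$ converge almost everywhere to $D\bA(\nabla\bl_0)$.

For a fixed test function, \eqref{eq:approx} gives $\int a_i\nabla\bv_i\cdot\nabla\phi=O(m_i)$. Dividing by $m_i^{1/2}$, we find that each component of $\overline\bv$ solves $\dv(a\nabla\overline v_\pm)=0$ in all of $D_1$, including across $L$. Hence $\overline\bv=0$.
\end{proof}

For the rest of this subsection we fix a flat sequence with $m_i>0$, and \emph{any} solutions $\bh_i$ of \eqref{eq:system} on $D_1$ such that $\bv_i=\bu_i-\bh_i$ satisfies
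\begin{equation}\label{eq:small}
\int_{D_1}|\bv_i|^2=o(m_i).
\end{equation}
Then $\bh_i\to\bl_0$ locally smoothly. On any compact subset of $D_1$, for large $i$, the graphs of $h_{i,\pm}$ are minimal and $|\nabla\bv_i|\leq C$, while $\bv_i\to0$ uniformly. Define measures on $D_1$, with values in nonnegative symmetric $(n-1)\times(n-1)$ matrices, by
\[
\nu_i(E)=\sum_\pm\int_{E\cap\Omega_i}\frac{\partial_zv_{i,\pm}\otimes\partial_zv_{i,\pm}}{\omega(\nabla u_{i,\pm})}\,dw+\int_{\pi^{-1}(E\cap K_i)}N_z\otimes N_z\,d\|V_i\| .
\]

\begin{proposition}\label{prop:defect}
If $\eta$ is sufficiently small then, along a subsequence, the measures
\[
m_i^{-1}\mu_i,\qquad m_i^{-1}|\nabla\bv_i|^2\,dw,\qquad m_i^{-1}\nu_i
\]
converge on $D_1$ to measures $\overline\mu$, $\mathcal{E}$, $\nu$ supported on $L$. The trace $\gamma=\tr\nu$ satisfies $C_\eta^{-1}\overline\mu\leq\gamma\leq C\overline\mu$.
\end{proposition}

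\begin{proof}
Let $\chi\in C_c^\infty(D_1)$. The local Lipschitz constant of $\chi^2\bv_i$ is at most $C\chi^2+o(1)$. Testing \eqref{eq:approx} and \eqref{eq:system} with this function, and using \eqref{eq:small}, gives
\[
\int\chi^2|\nabla\bv_i|^2\leq C\int\chi^2\,d\mu_i+o(m_i).
\]
So the limits exist along a subsequence, and $\mathcal{E},\gamma\leq C\overline\mu$. By Lemma~\ref{lem:flat} they are supported on $L$.

For the lower bound let $U'\Subset U\Subset D_1$ be open. By Lemma~\ref{lem:approx}(iii) and Vitali's lemma, there are disjoint discs $D_{2\ell_j}(w_j)$, with $w_j\in U'$ and $\ell_j=\ell_i(w_j)>0$, whose fivefold enlargements cover $\mu_i$-almost all of $U'$. For large $i$ these discs lie in $U$, by Lemma~\ref{lem:flat}. Lemma~\ref{lem:approx}(ii) gives
\[
\mu_i(U')\leq C\eta\sum_j\ell_j^n .
\]
We apply Lemma~\ref{lem:stop} to each disc. If the tilt is at least $\delta/2$, then $|\nabla\bv_i|\geq\delta/4$ on $\Omega_{w_j,2\ell_j}$, and so $\int_{D_{2\ell_j}(w_j)}|\nabla\bv_i|^2\geq c\delta^2\ell_j^n$. Otherwise \eqref{eq:neck} holds. Since $\partial_z\bh_i\to0$ uniformly on $U$, this gives $\tr\nu_i(D_{2\ell_j}(w_j))\geq\frac14c_\eta\ell_j^n$ for large $i$. We sum over $j$ and pass to the limit. As $U',U$ are arbitrary,
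\[
\overline\mu\leq C\eta\delta^{-2}\mathcal{E}+C\eta c_\eta^{-1}\gamma .
\]
Here $\mathcal{E}\leq C\overline\mu$ with $C$ independent of $\eta$, so the first term can be absorbed when $\eta$ is small.
\end{proof}

From now on $\delta,\eta$ are fixed, and constants may depend on them. We next express integrals over $V_i$ in terms of $\nu$.

Let $F_i(X,N)$ be smooth functions, even in $N$, which vanish unless $\pi(X)$ lies in a fixed compact subset of $D_1$. Suppose that they converge smoothly to $F$. The integral of $F_i$ over the graph of $u$ has the form $\int g_i(w,u,\nabla u)\,dw$, where $g_i(w,t,p)$ is $\omega(p)$ times the corresponding value of $F_i$. We write
\[
\mathcal{T}_i=\sum_\pm\int_{D_1}\big(g_i+v_{i,\pm}\,\partial_tg_i+\nabla v_{i,\pm}\cdot\partial_pg_i\big)(w,h_{i,\pm},\nabla h_{i,\pm})\,dw
\]
for its first order expansion about $\bh_i$.

\begin{lemma}\label{lem:expand}
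Suppose that on $L$ we have $F=\langle\mathsf{B}(z)N_z,N_z\rangle$ for a matrix valued function $\mathsf{B}$. Then
\[
\int F_i\,d\|V_i\|=\mathcal{T}_i+m_i\Big(\int\mathsf{B}:d\nu+o(1)\Big).
\]
Moreover, $\mathcal{T}_i=0$ if $F_i=\dv_{N^\perp}Z_i$ for a vector field $Z_i$ tangent to the graphs of both $h_{i,\pm}$.
\end{lemma}

\begin{proof}
On $L$ the limiting integrand is $\langle\mathsf{B}p_z,p_z\rangle/\omega(p)$, which vanishes together with its $p$-gradient at $p=\pm\lambda\be_y$. Recall that $K_i$ approaches $L$, that $\bv_i\to0$, and that $\nabla\bv_i$ is bounded. It follows that the integrand of $\mathcal{T}_i$ tends to zero uniformly on $K_i$. Likewise $F_i-\langle\mathsf{B}N_z,N_z\rangle\to0$ uniformly on the support of $V_i$ over $K_i$. So, up to $o(m_i)$, the contribution of $K_i$ to $\int F_i\,d\|V_i\|-\mathcal{T}_i$ is $\int_{K_i}\mathsf{B}:d\nu_i$.

The contribution of $\Omega_i$ is the integral of the Taylor remainder. For each sheet, with $v=v_{i,\pm}$ and $u=u_{i,\pm}$, this remainder is
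\[
\frac{\langle\mathsf{B}\,\partial_zv,\partial_zv\rangle}{\omega(\nabla u)}+O\big((|y|+o(1))|\nabla v|^2\big)+O\big(|v|^2+|v||\nabla v|\big).
\]
To see this, compare the $p$-Hessian of $g_i$ with that of the limiting integrand on $L$. The first error integrates to $o(m_i)$ because $\mathcal{E}$ is supported on $L$, and the second does so by \eqref{eq:small}. This proves the expansion.

For the last claim, let $h=h_{i,\pm}$ and let $v$ be smooth. The first variation along $Z_i$ of the graph of $h+sv$ is $-\int\langle\mathbf{H},Z_i\rangle$. This is $O(s^2)$, since both $\mathbf{H}$ and the normal part of $Z_i$ are $O(s)$. So the terms of order zero and one in $s$ vanish. By approximation the same holds for Lipschitz $v$.
\end{proof}

Any smooth compactly supported field $Z$ over $D_1$ which is tangent to both hyperplanes of $\bC$ is a smooth limit of such fields $Z_i$. Indeed, we express $Z$ in the coordinates $(x-\lambda y,\,x+\lambda y,\,z)$, and use the same expression in the coordinates $(x-h_{i,+},\,x-h_{i,-},\,z)$.

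\begin{proposition}\label{prop:div}
On $L\cap D_1$ we have $\dv(\nu+\gamma I)=0$. Consequently, for $w\in L\cap D_1$, the ratio $s^{-n}\gamma(D_s(w))$ is nonincreasing for $0<s<1-|w|$.
\end{proposition}

\begin{proof}
Let $\Phi(z)$ be a smooth vector field with compact support in $L\cap D_1$. Let $\chi(x,y)$ be a cutoff function with small support, equal to $1$ near the origin. The field
\[
Z=\chi\,\big(-x\dv\Phi,\ -y\dv\Phi,\ \Phi\big)
\]
is tangent to both hyperplanes. On $L$ we have
\[
\dv_{N^\perp}Z=\dv Z-\langle D_NZ,N\rangle=-\langle D\Phi\,N_z,N_z\rangle-|N_z|^2\dv\Phi .
\]
Since $V_i$ is stationary, Lemma~\ref{lem:expand} gives $\int D\Phi:d(\nu+\gamma I)=0$.

For the second claim take $w$ as the origin of $L$, and let $\Phi=\zeta(|z|/s)z$ with $\zeta$ a nonincreasing cutoff function. The matrix $\nu+\gamma I$ has trace $n\gamma$ and is at least $\gamma I$. Therefore
\[
n\int\zeta(|z|/s)\,d\gamma\geq-\int\frac{|z|}{s}\,\zeta'(|z|/s)\,d\gamma=s\frac{d}{ds}\int\zeta(|z|/s)\,d\gamma .
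\]
We conclude by letting $\zeta$ tend to the indicator function of $[0,1)$.
\end{proof}

\subsection{Three annulus lemma}
Say that $D_r(w)$ is \emph{$\Lambda$-doubling} if
\[
\mu(D_r(w))\leq\Lambda\,\mu(D_{r/4}(w)).
\]
The next result shows that doubling at one scale gives a lower bound at smaller scales. It is essential that the constant $c_0$ does not depend on $\Lambda$ or $\theta$.

\begin{proposition}\label{prop:three}
There is $c_0>0$ such that, for all $\Lambda>1$ and $\theta\in(0,1/4]$, there is $\epsilon>0$ with the following property. Suppose that $D_r(w)$ is $\epsilon$-flat and $\Lambda$-doubling, with $w=(y,z)$. If $w'=(y',z')$ satisfies $|w'-w|\leq r/4$ and $|y'-y|\leq\epsilon r$, then
\[
\mu(D_{\theta r}(w'))\geq c_0\theta^n\mu(D_{r/4}(w)).
\]
\end{proposition}

\begin{proof}
Suppose that this fails along a flat sequence. Then $m_i>0$, and we may assume $w_i'\to w'\in L$ with $|w'|\leq1/4$. By Proposition~\ref{prop:height} we can apply Propositions~\ref{prop:defect} and~\ref{prop:div}. They give
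\begin{align*}
\liminf_i m_i^{-1}\mu_i(D_\theta(w_i'))&\geq\overline\mu(D_{\theta/2}(w'))\geq c\,\theta^n\,\overline\mu(D_{3/5}(w'))\\
&\geq c\,\theta^n\limsup_i m_i^{-1}\mu_i(D_{1/4}),
\end{align*}
with $c$ independent of $\Lambda,\theta$. The last limit is at least $1/\Lambda>0$, so we have a contradiction for $c_0=c/2$.
\end{proof}

We also need the fact that necks lower the density. This is a form of Simon's estimate \cite{Sim} for $\int|N_z|^2$.

\begin{proposition}\label{prop:density}
Given $\kappa>0$, there are $\epsilon,C_\kappa>0$ with the following property. If $D_r(w)$ is $\epsilon$-flat and $V$ has a point of density at least $2$ over $w$, then
\[
r^{-n}\mu(D_{r/2}(w))\leq C_\kappa e(w,r)^2+\kappa\,m(w,r).
\]
\end{proposition}

\begin{proof}
Otherwise there is a flat sequence with $\mu_i(D_{1/2})>i\,e_i^2+\kappa m_i$, where $e_i=e(0,1)$, and with points $X_i\to0$ of density at least $2$. Then \eqref{eq:small} holds with $\bh_i$ the pair achieving $e_i$, and the limit defect satisfies $\overline\mu(\overline{D_{1/2}})\geq\kappa$.

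Let $\psi(X)\geq0$ be a smooth nonincreasing function of $|X|^2$, positive on $B_{3/4}$ and supported in $B_{9/10}$. Let $I_\psi$ be its integral over a hyperplane through the origin. Set $Z=\psi(X)\,(x,y,0)$, choose corresponding fields $Z_i$ as above, and put
\[
F_i=\psi(X-X_i)-\dv_{N^\perp}Z_i .
\]
On $L$ the limit of $F_i$ is $-\psi|N_z|^2$. By stationarity, the monotonicity formula and Lemma~\ref{lem:expand},
\begin{equation}\label{eq:dens}
2I_\psi\leq\int F_i\,d\|V_i\|=\mathcal{T}_i-m_i\Big(\int\psi\,d\gamma+o(1)\Big).
\end{equation}

Only $\psi(X-X_i)$ contributes to $\mathcal{T}_i$. Let $\rho_\pm$ be the distance from $X_i$ to the graph of the affine function $h_{i,\pm}$. The integral of $\psi(X-X_i)$ over this hyperplane is at most $I_\psi-c\rho_\pm^2$. Its normal derivative there is $O(\rho_\pm)$, so the first order term is at most $C\rho_\pm\|\bv_i\|_{L^2}$. Hence
\[
\mathcal{T}_i\leq2I_\psi+C\|\bv_i\|_{L^2}^2=2I_\psi+o(m_i).
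\]
Now \eqref{eq:dens} gives $\int\psi\,d\gamma=0$. By Proposition~\ref{prop:defect} this contradicts $\overline\mu(\overline{D_{1/2}})\geq\kappa$.
\end{proof}

\section{Covering argument}

In this section $V$ is as in \S\ref{ss:setup} and has density at least $2$ at the origin. In particular $0\in K$. Our goal is to show that the defect vanishes on $D_1$.

\subsection{Decay at the origin}

\begin{proposition}\label{prop:centre}
Given $\epsilon>0$ and $\Lambda>1$, the following hold if $V$ is sufficiently close to $\bC$.
\begin{itemize}
\item[(a)] We have $f(0,s)\leq\epsilon$ and $m(0,s)\leq s^\beta$ for all $s\leq5$, where $\beta>0$ is a fixed constant.
\item[(b)] No disc $D_r(0)$ with $r\leq1$ and $\mu(D_r)>0$ is $\Lambda$-doubling.
\end{itemize}
\end{proposition}

\begin{proof}
We omit the centre $0$ from the notation. If $D_r$ is sufficiently flat, Proposition~\ref{prop:density} with $\kappa=\theta_1^n/4$ gives
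\[
m(\theta_1r)\leq C_1e(r)^2+\tfrac14m(r).
\]
Let $b=1/(8C_1)$. By \eqref{eq:decay} and Proposition~\ref{prop:height} (or Lemma~\ref{lem:energy}, if $m(r)=0$), sufficiently flat discs also satisfy
\[
e(\theta_1r)^2\leq\tfrac18e(r)^2+\tfrac b4m(r).
\]
So there is $\epsilon_1>0$ such that $E=e^2+bm$ satisfies $E(\theta_1r)\leq\frac12E(r)$ whenever $D_r$ is $\epsilon_1$-flat.

Define $\beta$ by $\theta_1^\beta=1/2$. If $D_{\theta_1^k}$ is $\epsilon_1$-flat, then iterating gives $m(s)\leq Cf(5)^2s^\beta$ for $s\in[\theta_1^{k+1},5]$. By Lemma~\ref{lem:drift} we have $f(s)\leq Cf(5)$ in the same range, with $C$ independent of $k$. When $f(5)$ is small it follows that $D_{\theta_1^{k+1}}$ is also $\epsilon_1$-flat. This proves (a) by induction.

For (b), let $c_1=4^{-n}c_0$ and fix $\theta\leq1/4$ with $\theta^\beta<c_1$. We may increase $\Lambda$ so that $\Lambda\geq(c_1\theta^n)^{-1}$. By (a), we may assume that all discs $D_r$ with $r\leq1$ are flat enough to apply Proposition~\ref{prop:three} with parameters $\Lambda$ and $\theta/4$. If $D_r$ is $\Lambda$-doubling, we obtain
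\[
\mu(D_{\theta r/4})\geq c_1\theta^n\mu(D_{r/4})\geq\Lambda^{-1}\mu(D_{\theta r}).
\]
Thus $D_{\theta r}$ is again $\Lambda$-doubling. Iterating gives $m(\theta^kr/4)\geq c_1^k\,m(r/4)$ for all $k$. By (a) this forces $m(r/4)=0$, and then $\mu(D_r)=0$.
\end{proof}

\subsection{The covering argument}

\begin{proposition}\label{prop:vanish}
If $V$ is sufficiently close to $\bC$, then $\mu(D_1)=0$.
\end{proposition}

\begin{remark}
If $\mu$ is not zero, its fast decay at the origin produces a thin shell which carries much more mass than the disc it encloses. Proposition~\ref{prop:three} forces a definite fraction of that mass to be present further inside.
\end{remark}

\begin{proof}
We will choose a large constant $\Gamma$, then a larger constant $\Lambda$, and finally take $V$ close to $\bC$ depending on both.

Suppose that $\mu(D_1)>0$. For large integers $j$ let
\[
t_j=\inf\{t>0:\mu(\overline{D_t})\geq\Gamma^{-j}\}.
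\]
These radii are nonincreasing, they lie in $(0,1)$ by Proposition~\ref{prop:centre}(a), and $\mu(D_{t_j})\leq\Gamma^{-j}\leq\mu(\overline{D_{t_j}})$. The gaps $d_j=t_j-t_{j+1}\geq0$ tend to zero. So there are arbitrarily large $j$ such that $d_j\leq d_i$ for $j-64\leq i\leq j$. Fix such a $j$, and write $t=t_j$, $d=d_j$ and $Q=\mu(\overline{D_t})>0$. Since $t+64d\leq t_{j-64}$, we have
\begin{equation}\label{eq:shell}
\mu(D_{t-d})\leq\Gamma^{-1}Q,\qquad\mu(D_{t+64d})\leq\Gamma^{64}Q .
\end{equation}

We first note that $16d\leq t$. If not, then $5t\leq1$ because $j$ is large, and \eqref{eq:shell} gives $0<\mu(D_{5t})\leq\Gamma^{64}\mu(D_{5t/4})$. For $\Lambda\geq\Gamma^{64}$ this contradicts Proposition~\ref{prop:centre}(b).

Let $Y=(K\cap\overline{D_t})\setminus D_{t-d}$ and $s_k=4^{-k}t$ for $k\geq0$. Let $Y_1$ be the set of $w\in Y$ for which some disc $D_{s_k}(w)$ with $s_k\geq16d$ is $\Lambda$-doubling. Put $Y_2=Y\setminus Y_1$. We estimate the (outer) measures of these two sets separately.

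Let $w=(y,z)\in Y_1$, and let $s$ be the largest of its doubling radii $s_k$. For $\Lambda\geq4^{n+1}$ we have $m(w,s_{k+1})\leq\frac14m(w,s_k)$ whenever $s_k>s$. By Lemma~\ref{lem:drift},
\[
f(w,s')\leq Cf(w,t)\qquad\text{for }s'\in[s,t].
\]
For $s'\in[t,4]$ we have $f(w,s')\leq Cf(0,s'+t)$. So by Proposition~\ref{prop:centre}(a), the disc $D_s(w)$ is as flat as we wish when $V$ is close to $\bC$. Applying Lemma~\ref{lem:flat} to discs centred at the origin, we can also make $|y|/|w|$ as small as we wish.

We may therefore apply Proposition~\ref{prop:three} to $D_s(w)$, with $\theta=1/16$ and
\[
w'=w-\frac s8\,\frac w{|w|}.
\]
Since $16d\leq s\leq t$ and $|w|\geq t/2$, the disc $D_{s/16}(w')$ lies in both $D_{s/4}(w)$ and $D_{t-d}$. Hence
\[
\mu(D_{s/4}(w))\leq16^nc_0^{-1}\,\mu\big(D_{s/4}(w)\cap D_{t-d}\big).
\]
By the Besicovitch covering theorem and \eqref{eq:shell},
\begin{equation}\label{eq:Y1}
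\mu(Y_1)\leq C_2\,\mu(D_{t-d})\leq C_2\Gamma^{-1}Q ,
\end{equation}
where $C_2$ is independent of $\Gamma$ and $\Lambda$.

Next consider $Y_2$. If $d=0$, then $m(w,s)\to0$ as $s\to0$ at each $w\in Y_2$, and so $\mu(Y_2)=0$ by Lemma~\ref{lem:approx}(iii). If $d>0$, let $s$ be the smallest of the radii $s_k\geq16d$, so that $s<64d$. Cover $Y_2$ by discs $D_{s/4}(w)$ whose centres lie in $Y_2$ and are $s/4$-separated. Each satisfies $\mu(D_{s/4}(w))\leq\Lambda^{-1}\mu(D_s(w))$. The discs $D_s(w)$ have bounded overlap and lie in $D_{t+64d}$. In both cases, then,
\begin{equation}\label{eq:Y2}
\mu(Y_2)\leq C_3\Lambda^{-1}\Gamma^{64}Q ,
\end{equation}
with $C_3$ depending only on $n$.

Adding \eqref{eq:Y1}, \eqref{eq:Y2} and the first estimate in \eqref{eq:shell}, we obtain
\[
Q\leq\big((1+C_2)\Gamma^{-1}+C_3\Lambda^{-1}\Gamma^{64}\big)Q .
\]
This is a contradiction for $\Gamma=4(1+C_2)$ and $\Lambda$ sufficiently large.
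\end{proof}

\section{Proof of Main Theorem}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{thm:eps}]
First suppose that $V$ is admissible in $B_{20}$, is close to $\bC$, and has density at least $2$ at the origin. Its restriction to $(-15,15)\times D_{10}$ is as in \S\ref{ss:setup}, so $\mu(D_1)=0$ by Proposition~\ref{prop:vanish}. By Lemma~\ref{lem:energy}, $\bu$ solves \eqref{eq:system} in $D_1$. By \eqref{eq:interior} and the remarks after it, $u_\pm$ are smooth minimal graphs over $D_{1/2}$, which converge smoothly to $\pm\lambda y$ as $V\to\bC$. Neither $V$ nor these graphs have any mass over $K\cap D_1$. So over $D_{1/2}$ the restricted varifold is the sum of the two graphs.

Now let $V_i\to\bC$ be admissible in $B_1$, each with a point of density at least $2$ in $B_{1/2}$. It suffices to prove (ii) for large $i$ along a subsequence, so we may assume that these points converge. Let $A$ be the set of $X\in L\cap B_{3/4}$ which are limits of points $X_i$ at which $V_i$ has density at least $2$. By upper semicontinuity of the density, $A$ is not empty.

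Given $X\in A$, we apply the first paragraph to $100(V_i-X_i)$. For large $i$ it shows that in $B_{1/300}(X)$ the varifold $V_i$ is the sum of two minimal graphs converging smoothly to the hyperplanes of $\bC$. These graphs cross along submanifolds which converge to $L$. Hence $A$ contains $L\cap B_{3/4}\cap B_{1/300}(X)$, and it follows that $A=L\cap B_{3/4}$.

We cover $L\cap\overline{B_{1/2}}$ by finitely many of these balls, and use Allard's theorem away from $L$. The local sheets are distinguished by their slopes, so they fit together into two graphs. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The density of $V$ at $X_0$ is $2$, and suitable rescalings of $V$ about $X_0$ are arbitrarily close to the given cross. Alternative (i) of Theorem~\ref{thm:eps} fails for these rescalings, so (ii) holds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{All} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972).

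\bibitem{AA} W.~K. Allard and F.~J. Almgren, \emph{The structure of stationary one dimensional varifolds with positive density}, Invent. Math. \textbf{34} (1976).

\bibitem{BK} S. Becker-Kahn, \emph{Transverse singularities of minimal two-valued graphs in arbitrary codimension}, J. Differential Geom. \textbf{107} (2017).

\bibitem{Bi} Y. Bi, \emph{Minimal surfaces with density two at infinity}, arXiv:2611.08212.

\bibitem{CES} M. Colombo, N. Edelen and L. Spolaor, \emph{The singular set of minimal surfaces near polyhedral cones}, J. Differential Geom. \textbf{120} (2022).

\bibitem{DMS} L. Diening, J. M\'alek and M. Steinhauer, \emph{On Lipschitz truncations of Sobolev functions (with variable exponent) and their selected applications}, ESAIM Control Optim. Calc. Var. \textbf{14} (2008).

\bibitem{FS} E.~B. Fabes and D.~W. Stroock, \emph{The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations}, Duke Math. J. \textbf{51} (1984).

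\bibitem{Gia} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton University Press, 1983.

\bibitem{GL} R. Gulliver and H.~B. Lawson, \emph{The structure of stable minimal hypersurfaces near a singularity}, Proc. Sympos. Pure Math. \textbf{44} (1986).

\bibitem{Law} H.~B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. \textbf{92} (1970).

\bibitem{Lin} F.-H. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. \textbf{149} (1999).

\bibitem{LSS} J.~D. Lotay, F. Schulze and G. Sz\'ekelyhidi, \emph{Ancient solutions and translators of Lagrangian mean curvature flow}, arXiv:2204.13836.

\bibitem{MPR} W.~H. Meeks, J. P\'erez and A. Ros, \emph{Local removable singularity theorems for minimal laminations}, J. Differential Geom. \textbf{103} (2016).

\bibitem{MW} W.~H. Meeks and M. Wolf, \emph{Minimal surfaces with the area growth of two planes; the case of infinite symmetry}, J. Amer. Math. Soc. \textbf{20} (2007).

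\bibitem{MinW} P. Minter and N. Wickramasekera, \emph{A structure theory for stable codimension 1 integral varifolds with applications to area minimising hypersurfaces mod $p$}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem{OAI} OpenAI, \emph{Almost-everywhere regularity of stationary integral varifolds}, preprint, 2026.

\bibitem{SimGMT} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{Sim} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. \textbf{38} (1993).

\bibitem{Whi} B. White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. \textbf{148} (2009).

\bibitem{Wic} N. Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. \textbf{179} (2014).

\end{thebibliography}

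\end{document}
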